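\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bk}{\mathbf k}
\newcommand{\bo}{\mathbf o}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textsc{Universality for equations with two catalytic variables}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the asymptotic behaviour of positive non-linear polynomial equations with two catalytic variables and discrete differences of any order. These equations count fully parked trees with two kinds of cars. There are exactly two regimes, told apart by the variance of a random walk hidden in the trees. When the variance is infinite, the coefficients are asymptotic to $Cx_c^{-n}n^{-3}(\log n)^{-2}$, a universal form which replaces the $n^{-5/2}$ of one catalytic variable. Finite variance requires a correlation of at most $-1/\sqrt2$, and then the tail exponent is that of Brownian motion in a cone. The logarithm comes from a quasiconformal gluing along the zero set of the kernel.
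\end{abstract}

\section{Introduction}

\paragraph{From one catalytic variable to two.}
Polynomial equations with one catalytic variable govern the enumeration of planar maps and of many related objects. Their solutions are algebraic, by Bousquet-M\'elou \& Jehanne \cite{BJ}, and for positive irreducible equations the asymptotics are universal. In the linear case the polynomial factor is $n^{-3/2}$, even for systems, as shown recently by Banderier \& Drmota \cite{BD}. In the non-linear case it is $n^{-5/2}$. This was proved for differences of order one by Drmota, Noy \& Yu \cite{DNY} (see also \cite{Sch}), for order two under an additional hypothesis by Drmota \& Hainzl \cite{DH}, and for every order by Contat \& Curien \cite{CC}.

With \textbf{two} catalytic variables, algebraicity is lost. Linear equations count walks in the quadrant \cite{BM,FIM}, and their exponent, found by Denisov \& Wachtel \cite{DW}, varies continuously with the weights. As far as we know, no general asymptotic result was available for non-linear equations. We consider here
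\begin{equation}\label{eq:main}
F(x,y)=x\,Q\big(y,(\Delta^sF)_{s\in\cS}\big),\qquad 
\Delta^s\sum_{p\in\N^2}f(p)y^p:=\sum_{p\ge s}f(p)y^{p-s},
\end{equation}
where $y=(y_1,y_2)$, the set $\cS\subset\N^2=\{0,1,\dots\}^2$ is finite, and $Q(y,(f_s)_{s\in\cS})$ is a polynomial with non-negative coefficients which depends on every $f_s$. Vectors are compared coordinatewise. We attach to \eqref{eq:main} a number $x_c\in(0,\infty)$ and a centered random vector $\bk\in\mathbb Z^2$, both defined after \eqref{eq:kernel} below.

\begin{theorem}\label{thm:main}
Suppose that $Q$ satisfies the branching, connectivity and aperiodicity assumptions $(*)$ of Section~\ref{sec:model}, and put $a_n=[x^n]F(x,0,0)$.
\begin{itemize}
\item[\rm(A)] If $\E|\bk|^2=\infty$, then for some $C>0$
$$a_n\sim C\cdot x_c^{-n}\cdot n^{-3}(\log n)^{-2}\qquad\text{as }n\to\infty.$$
\item[\rm(B)] If $\E|\bk|^2<\infty$, then the correlation $\varrho$ of $\bk_1$ and $\bk_2$ is at most $-1/\sqrt2$, and
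$$\sum_{m\ge n}a_mx_c^m=n^{-\kappa+o(1)},\qquad\text{where }\kappa=\frac{\pi}{\arccos(-\varrho)}\ge4.$$
\end{itemize}
\end{theorem}

So branching restores universality, unless the two variables are strongly anticorrelated. Both cases occur, and (A) can often be read directly from the equation.

\begin{proposition}\label{prop:occur}
Among the equations satisfying $(*)$:
\begin{itemize}
\item[\rm(i)] Case {\rm(A)} holds if $Q=\sum_j\varphi_j(y_1)\varphi_j(y_2)\Phi_j(f_{(0,0)},f_{(1,1)},\dots,f_{(K,K)})$ for polynomials $\varphi_j,\Phi_j$ with non-negative coefficients.
\item[\rm(ii)] Case {\rm(A)} is preserved by small changes of the non-zero coefficients of $Q$.
\item[\rm(iii)] Case {\rm(B)} occurs, with arbitrarily large values of $\kappa$.
\end{itemize}
\end{proposition}

\begin{corollary}\label{cor:Dfinite}
In case {\rm(A)}, if $Q$ has rational coefficients, then $F(x,0,0)$ is not D-finite. In particular it is not algebraic.
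\end{corollary}

\paragraph{Parking with two kinds of cars.}
The link between catalytic equations and parking on trees \cite{LP}, as used in \cite{CC}, carries over to two variables. Red and blue cars arrive on the vertices of a rooted tree and drive towards the root. The edges carry red and blue spots, and each car takes the first free spot of its colour. A monomial $y^cf_{s_1}\cdots f_{s_j}$ of $Q$ describes a vertex which receives $c\in\N^2$ cars and has $j$ children, with $s_1,\dots,s_j$ spots on the edges leading to them. The \textbf{flux} leaving this vertex is $c+\sum_i(p_i-s_i)$, where $p_i$ is the flux of the $i$th child. The tree is \textbf{fully parked} if $p_i\ge s_i$ at every edge. Decomposing at the root shows that
$$F(x,y)=\sum_pW_p(x)y^p=\sum_{n,p}W_{n,p}x^ny^p,$$
where $W_{n,p}$ is the total weight of fully parked trees with $n$ vertices and root flux $p$. Proposition~\ref{prop:occur}(i) covers independent and identically distributed colours on a Bienaym\'e--Galton--Watson tree.

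\paragraph{The hidden random walk.}
The \textbf{kernel} of \eqref{eq:main} is the series with non-negative coefficients
\begin{equation}\label{eq:kernel}
L(x,y)=\sum_{s\in\cS}y^{-s}Q_s(x,y),\qquad Q_s=x\,\frac{\partial Q}{\partial f_s}\big(y,(\Delta^{s'}F)_{s'}\big).
\end{equation}
Let $x_c$ be the supremum of those $x>0$ such that $L(x,y)<1$ for some $y\in(0,\infty)^2$. We shall see that $L(x_c,\cdot)$ has minimum $1$, attained at a single point $y_c$. Hence there is a random pair $(\mathbf n,\bk)$ such that
$$\E[x^{\mathbf n}y^{\bk}]=L(x_cx,y_cy).$$
When one moves a step towards the root along a branch of a large tree, $\bk$ is the change of flux and $\mathbf n$ is the change of volume. The idea of studying this walk is due to Contat \& Curien \cite{CC}. In case (A) it has a universal scaling limit, in which the two fluxes become proportional, but only at logarithmic speed.

\begin{theorem}[Universal limit of the walk]\label{thm:walk}
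In case {\rm(A)} there are constants $\gamma_1,\gamma_2,\mathfrak b>0$ with the following property. Put
$$\bar k_i=\frac{k_i}{\gamma_i},\qquad k^\parallel=\frac{\bar k_1+\bar k_2}2,\qquad k^\perp=\bar k_1-\bar k_2,\qquad \sigma_R=\frac{3\log R}{\mathfrak bR^2}.$$
As $R\to\infty$, the sum of $\lfloor R^{3/2}\rfloor$ independent copies of $\big(\sigma_R\mathbf n,\ \frac1R\bk^\parallel,\ \frac{\log R}{\pi R}\bk^\perp\big)$ converges in law. For $\Re w\ge0$, $Z\in i\mathbb R$ and $\Theta\in\mathbb R$, the limit satisfies $\E[e^{-wX_0-ZX_1-i\Theta X_2}]=e^{-\psi(w,Z,\Theta)}$, where
$$\psi=(\tau-Z)\sqrt{Z+2\tau},\qquad\tau=\sqrt{w+\Theta^2}.$$
\end{theorem}

\paragraph{Gluing along the kernel curve.}
Here is the idea of the proof. As in the quadratic method of Tutte and Brown \cite{Br}, the square of $1-L$ is essentially a discriminant. This discriminant involves only the weights $W_p$ with $p$ close to an axis. It cannot be computed, but positivity alone forces it to vanish to order three, and in case (A) to begin with a perfect cube. It also vanishes doubly on the curve $\{L=1\}$. This relates a function of $y_1$ to a function of $y_2$. We glue the two functions along the curve and remove an isolated singularity, and the logarithm appears. The same gluing gives the volume scale $\sigma_R$ and the growth of a harmonic function of the walk. These determine the singularity of $F(x,0,0)$.

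Gluing along a kernel curve is a classical tool for linear problems in the quadrant \cite{CB,FIM}. Hoang, Raschel \& Tarrago \cite{HRT} and Hoang \cite{Hoa} used it to construct harmonic functions, the latter through conformal welding. The functions we glue are approximate versions of Tutte's invariants \cite{BBR}. In those works the kernel is given, whereas here it depends on the unknown series.

\section*{Table of notation}
\begin{tabular}{ll}
$a\lesssim b$, $a\asymp b$ & $a\le Cb$; both $a\lesssim b$ and $b\lesssim a$ (the constants $c,C>0$ may change)\\
$\|\cdot\|$ & $\ell^1$ norm; for a matrix, the supremum of the $\ell^1$ norms of its rows and columns\\
$\dot F$ & $x\,\partial_xF$\\
$\mathbb H$ & the closed half-plane $\{\Re\lambda\ge0\}$\\
$K$ & an integer such that $\cS\subset[0,K]^2$\\
$\cL$, $G$ & linearized operator and Green function $(1-\cL)^{-1}$\\
$B_s$, $N$, $D$ & boundary series and discriminant, Section~\ref{sec:disc}\\
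$z,\theta$ & coordinates with $\lambda_1=z/2+i\theta$ and $\lambda_2=z/2-i\theta$\\
$t$, $\Gamma$ & zero of $1-L$ in the variable $z$, and kernel curve, Section~\ref{sec:curve}\\
$w,Z,\Theta$ & rescaled variables, see \eqref{eq:scale}
\end{tabular}

\section{The parking model and its critical point}\label{sec:model}
In this section we state our assumptions and construct the point $(x_c,y_c)$.

\subsection{Linearization and standing assumptions}
We identify a series in $y$ with its sequence of coefficients. Then $\cQ(f)=Q(y,(\Delta^sf)_s)$ is a polynomial map of $\ell^1(\N^2)$. Put $\cL=x\cQ'(F)$, so that $\cL f=\sum_sQ_s\Delta^sf$. The matrix entry
$$\cL(p,q)=\sum_{s\le q}[y^{p-q+s}]Q_s$$
is a series in $x$. It counts trees with root flux $p$ in which a child of the root, of flux $q$, is marked and its subtree erased. Coefficientwise we have
\begin{equation}\label{eq:trans}
\cL(p,q)\le\cL(p+v,q+v)\le[y^{p-q}]L\qquad(v\in\N^2),
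\end{equation}
with equalities when $q\ge(K,K)$. Differentiating \eqref{eq:main} gives
\begin{equation}\label{eq:pointed}
\dot F=F+\cL\dot F=\sum_{m\ge0}\cL^mF.
\end{equation}

\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Standing assumptions $(*)$.}
\begin{enumerate}
\item \emph{(Branching)} $Q$ has total degree at least $2$ in the variables $f_s$.
\item \emph{(Connectivity)} No $W_p$ is the zero series. If $p\in\N^2$ and $q\ge s$ for some $s\in\cS$, then $\cL^m(p,q)\ne0$ for some $m\ge1$.
\item \emph{(Aperiodicity)} $a_n>0$ for all large $n$.
\end{enumerate}
\end{minipage}}

\medskip
Connectivity says that each $W_p$ depends on every $W_q$ whose flux $q$ can occur away from the root. In the two examples below, $(*)$ is checked using only leaves and unary vertices.

\begin{example}[Independent colours]
The equation
$$F=x(1+y_1+y_1^2)(1+y_2+y_2^2)(1+\Delta^{(1,1)}F)^2$$
counts fully parked binary trees with at most two cars of each colour per vertex and one spot of each colour per edge. It belongs to case (A).
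\end{example}

\begin{example}[Exchanging colours]\label{ex:B}
For $g>0$ consider
$$F=x\Big(1+y_1\Delta^{(0,1)}F+y_2\Delta^{(1,0)}F+g\big(y_1F+y_2F+\Delta^{(1,0)}F+\Delta^{(0,1)}F+F^2\big)\Big).$$
We shall see that it belongs to case (B) when $g$ is small.
\end{example}

\begin{lemma}[First consequences]\label{lem:first}\
\begin{itemize}
\item[\rm(a)] For each $s\in\cS$, the series $L$ dominates coefficientwise a positive monomial times $\Delta^sF$. So on compact subsets of $(0,\infty)^3$, wherever $L$ is bounded, $F$ is bounded too, and each of $\dot F$, $\partial_{y_i}F$, $\partial_{y_i}^2F$ is $O(1+|\text{the same derivative of }L|)$.
\item[\rm(b)] For each $k\in\mathbb Z^2$, some power of $L$ contains a monomial $x^ay^k$ with $a\ge1$.
\item[\rm(c)] If $x,y_1,y_2\in\mathbb C^*$ are not all positive and $L(|x|,|y_1|,|y_2|)<\infty$, then $|L(x,y)|<L(|x|,|y_1|,|y_2|)$.
\end{itemize}
\end{lemma}

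\begin{proof}
(a) By branching, the domination holds for some $s'\in\cS$. We have $\cL F\le(\deg Q)F$ coefficientwise, and $\cL^m(s',s)\neq0$ for some $m$. By \eqref{eq:trans}, $W_{s'+v}\ge cx^aW_{s+v}$ for all $v\in\N^2$, so the domination holds for $s$. The bounds on $F$ then follow from \eqref{eq:main}.

(b) This is connectivity combined with \eqref{eq:trans}.

(c) If equality holds, the phase of $x^ny^p$ is constant on the support of $L$. By (a) it is constant on the set of $(n,p)$ with $W_{n,p}>0$ and $p\ge s$ for some $s\in\cS$. Every tree with two or more vertices is counted by $\cL F$, so the phase is constant on $\{(n,p):n\ge2,\ W_{n,p}>0\}$. This set contains $(n,0)$ for all large $n$, and a point above every large $p$. Hence $x,y_1,y_2$ are positive.
\end{proof}

\subsection{The critical point}

\begin{lemma}[Introducing $x_c,y_c$]\label{lem:crit}
The set $\Omega=\{(x,y)\in(0,\infty)^3:L<1\}$ is open, and $0<x_c<\infty$. For $x\le x_c$ the function $L(x,\cdot)$ has a unique minimizer $y(x)$, which is continuous in $x$. With $y_c=y(x_c)$ we have $L(x_c,y_c)=1$. As $x\uparrow x_c$, the sequences $(W_p(x)y(x)^p)_p$ have bounded first moments and converge in $\ell^1$ to their value at $x_c$.
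\end{lemma}

\begin{proof}
For $(x,y)\in\Omega$, the sequence $f=(W_p(x)y^p)_p$ is the least non-negative fixed point of a monotone polynomial map of $\ell^1$. This map depends continuously on $(x,y)$, and its derivative at $f$ has norm at most $L(x,y)<1$. For nearby parameters it is therefore a contraction of the non-negative part of a small ball around $f$. The fixed point in that ball dominates the least one, so $L$ remains below $1$. Thus $\Omega$ is open. The same argument at $x=0$, $f=0$ shows that it is non-empty.

By Lemma~\ref{lem:first}(b), $x_c<\infty$, and $L(x,\cdot)$ is coercive and strictly convex in $\log y$. It is also lower semicontinuous. This gives $y(x)$, which is analytic on $(0,x_c)$ with $\nabla_yL(x,y(x))=0$. Openness gives $L(x_c,\cdot)\ge1$, while Fatou's lemma gives $L(x_c,y)\le1$ at every limit point $y$ of $y(x)$. So $y(x)\to y_c$ and $L(x_c,y_c)=1$.

The exponents of $y_i$ in $L$ are at least $-K$, so $\nabla_yL=0$ bounds their first absolute moments. Lemma~\ref{lem:first}(a) transfers this bound to $F$. Together with pointwise convergence, it gives convergence in $\ell^1$.
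\end{proof}

We shall also need a quantitative implicit function theorem.

\begin{lemma}[Continuation]\label{lem:cont}
Suppose that $f=x_0\cQ(f)$, with $|x_0|\asymp1$ and $\|f\|\lesssim1$. Suppose that $G=(1-x_0\cQ'(f))^{-1}$ has operator norm at most $T$ on $\ell^1$ and that $\|Gf\|\le M$, where $T,M\ge1$. Then for $|x-x_0|\le c/(TM)$ the map $x\cQ$ has a unique fixed point within distance $c'/T$ of $f$. It is holomorphic in $x$ and lies within $CM|x-x_0|$ of $f$.
\end{lemma}

\begin{proof}
The equation for a fixed point $f+h$ reads
$$h=G\big[(x/x_0-1)f+O(|x-x_0|\,\|h\|+\|h\|^2)\big].$$
The right-hand side is a contraction of the ball of radius $c'/T$.
\end{proof}

\section{The underlying random walk}\label{sec:walk}
We now prove that $\bk$ is centered and separate the two cases of Theorem~\ref{thm:main}. Replacing $F(x,y)$ by $F(x_cx,y_cy)$ preserves the form of \eqref{eq:main}.

\begin{center}\emph{From now on $x_c=1$ and $y_c=(1,1)$.}\end{center}

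We put $x=e^{-\eps}$, $y_i=e^{-\lambda_i}$ and $\partial_i=\partial/\partial\lambda_i$. We write $L_\eps(\lambda)$, $F_\eps$, $\cL_\eps$ and so on, and omit the subscript when $\eps=0$. Likewise $W_p=W_p(1)$.

\subsection{The discriminant}\label{sec:disc}
Introduce the boundary series $B_s=\sum_{p\not\ge s}W_p(x)y^p$, and let
$$P(x,y,b,f)=xQ\big(y,(y^{-s}(f-b_s))_s\big)-f.$$
At the point $(x,y,B,F)$ we have $P=0$ and $P_f=L-1$. Let $\bo$ be this point at criticality. By branching, $P_{ff}(\bo)>0$. So near $\bo$ the equation $P_f=0$ has an analytic solution $f_*(x,y,b)$, and
$$2P_{ff}(\bo)\big(P(x,y,b,f)-P(x,y,b,f_*)\big)=P_f^2\,U^2,$$
where $U$ is real analytic and $U(\bo)=1$. Put $\mathcal D(x,y,b)=-2P_{ff}(\bo)P(x,y,b,f_*)$. Near the critical point we obtain the basic identity
\begin{equation}\label{eq:key}
D:=\mathcal D(x,y,B)=S^2,\qquad\text{where }S:=(1-L)\,U(x,y,B,F).
\end{equation}
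The numbers $c_s=\partial_{b_s}\mathcal D(\bo)=2P_{ff}(\bo)Q_s(1,1,1)$ are positive. With $N=\sum_sc_sB_s$ we can write
\begin{equation}\label{eq:split}
D=N+\mathcal R(x,y,B),\qquad\mathcal R\text{ analytic},\quad\nabla_b\mathcal R(\bo)=0.
\end{equation}
The coefficients $N_{n,p}$ of $N$ are non-negative and dominate those of each $B_s$ up to a constant. Put $N_p=\sum_nN_{n,p}$. It vanishes unless $\min(p_1,p_2)<K$, and so
\begin{equation}\label{eq:strip}
p_1p_2\lesssim|p|\quad\text{on the support of }N.
\end{equation}
By Lemma~\ref{lem:first}(b), for each $i$ some $s\in\cS$ has $s_i\ge1$. Hence $N_p>0$ on both axes.

\subsection{Expectation of $\bk$}

\begin{proposition}[No drift]\label{prop:drift}
We have $\E[\bk]=0$ and $\sum_pN_p|p|^3<\infty$.
\end{proposition}

\begin{proof}
For $x\le1$ close to $1$ and small $r\ge0$, evaluate all series at $(x,y_1(x)e^{-r},y_2(x))$. Primes denote derivatives in $r$. By Lemma~\ref{lem:crit}, identity \eqref{eq:key} applies and $F'$, $B_s'$ are uniformly bounded. The chain rule gives
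$$D'''=\sum_s\partial_{b_s}\mathcal D\cdot B_s'''+O\Big(1+\sum_sB_s''\Big).$$
We have $B_s'''\le0$, and $B_s''\le\eta|B_s'''|+C_\eta$ for every $\eta>0$. Therefore
\begin{equation}\label{eq:third}
D'''\le C-c\sum_s|B_s'''|.
\end{equation}
Take $r=0$ and let $x\uparrow1$. Then $L'=0$, $L''\ge0$ and $0<1-L\to0$, so $0<S\to0$ and $S'\to0$. Lemma~\ref{lem:first}(a) gives $|U''|\lesssim1+L''$, whence $S''=-L''U+(1-L)U''\le C$. It follows that $D\to0$, $D'\to0$ and $\limsup D''\le0$.

Taylor's formula and \eqref{eq:third} now give $0\le D\le Cr^3$ at $x=1$. Thus $L-1=O(r^{3/2})$, and $\E[\bk_1]=0$. Moreover, the third difference of $D$ at $0,r,2r,3r$ is $O(r^3)$, so $D'''$ is bounded along a sequence tending to $0$. By \eqref{eq:third}, $\sum_p N_pp_1^3<\infty$. The second coordinate is treated in the same way.
\end{proof}

We deduce an expansion of $D$ at $x=1$, for small $\lambda\in\mathbb H^2$. The series $B_s$ are $C^3$ on $\mathbb H^2$. By \eqref{eq:split}, every third derivative of $\mathcal R(1,y,B)$ is a constant plus $O(|\lambda|)$. By \eqref{eq:strip}, so are the mixed third derivatives of $N$, while $\partial_i^3N=-\sum_pN_pp_i^3e^{-\lambda_ip_i}+O(|\lambda|)$. Finally $D=o(|\lambda|^2)$, because $\bk$ is centered. Hence
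\begin{equation}\label{eq:exp}
D(\lambda)=C_3(\lambda)+A_1(\lambda_1)+A_2(\lambda_2)+E(\lambda).
\end{equation}
Here $C_3$ is a real cubic form, the derivatives of $E$ of order $j\le3$ are $O(|\lambda|^{4-j})$, and
$$A_i'''(\lambda)=\sum_pN_pp_i^3(1-e^{-\lambda p_i}),\qquad A_i(0)=A_i'(0)=A_i''(0)=0.$$

\subsection{The two regimes}

\begin{proposition}[Dichotomy]\label{prop:dicho}
We have $C_3(\lambda)=(\gamma_1\lambda_1+\gamma_2\lambda_2)^3$ with $\gamma_1,\gamma_2\ge0$. Moreover $\E|\bk|^2=\infty$ if and only if $\gamma_1\gamma_2>0$.
\end{proposition}

\begin{proof}
The functions $r^{-3/2}(L(r\lambda)-1)$ are locally bounded and non-negative for real $\lambda$, and their squares tend to $C_3$ as $r\to0$. By Vitali's theorem they converge, with all derivatives, to $h=\sqrt{C_3}$ on $(0,\infty)^2$. Since $L$ is a Laplace transform, $\partial_v^2h\ge0$ and $\partial_v^4h\ge0$ in every real direction $v$. At a point where $h>0$, choose $v\ne0$ with $\partial_vh=0$. Then
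$$0=\partial_v^4C_3=2h\,\partial_v^4h+6(\partial_v^2h)^2,$$
so $\partial_v^2h=0$. The function $h^{2/3}$ is homogeneous of degree one and $v$ is not radial, so the Hessian of $h^{2/3}$ vanishes at that point. Thus $C_3$ is the cube of a linear form, which is non-negative on the quadrant.

If $\gamma_1>0$ then $\bk_1$ has infinite variance. Conversely, suppose that $\gamma_1\gamma_2=0$ and $\E|\bk|^2=\infty$. For small $\eta>0$ choose $\lambda_1,\lambda_2>0$ with $L(\lambda_1,0)=L(0,\lambda_2)=1+\eta$. Both are $O(\sqrt\eta)$ and at least one is $o(\sqrt\eta)$. By \eqref{eq:exp},
$$D(\lambda)=D(\lambda_1,0)+D(0,\lambda_2)+O(\lambda_1\lambda_2|\lambda|^2)\sim2\eta^2,$$
so $L(\lambda)-1\sim\sqrt2\,\eta$. But $\bk$ is integrable and bounded below, so
$$L(\lambda)-1=2\eta+\E\big[(1-e^{-\lambda_1\bk_1})(1-e^{-\lambda_2\bk_2})\big]\ge2\eta-O(\lambda_1\lambda_2)=2\eta-o(\eta).$$
This is a contradiction.
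\end{proof}

\section{The logarithm, via quasiconformal gluing}\label{sec:log}
In this section we find the behaviour of $A_1$ and $A_2$ near $0$.

\begin{center}\emph{Until the end of Section~\ref{sec:proofA} we are in case {\rm(A)}.}\end{center}

We rescale $\lambda$, so that from now on $y_i=e^{-\lambda_i/\gamma_i}$ and $y^p=e^{-\lambda\cdot\bar p}$. Write $\lambda_1=z/2+i\theta$ and $\lambda_2=z/2-i\theta$, so that $\lambda\cdot\bar p=zp^\parallel+i\theta p^\perp$. Then \eqref{eq:exp} holds with $C_3=z^3$ and with $\bar p_i$ in place of $p_i$. Taking square roots, the sign being fixed by continuity from real $\lambda$, we get
\begin{equation}\label{eq:stable}
L(\lambda)-1=z^{3/2}+o(|\lambda|^{3/2}),\qquad\lambda\in\mathbb H^2.
\end{equation}
Differentiating \eqref{eq:exp} gives
\begin{equation}\label{eq:grad}
\partial_iD=3z^2+3\lambda_i^2\alpha_i(\lambda_i)+O(|\lambda|^3),
\end{equation}
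where
$$\alpha_i(\lambda)=\frac13\sum_pN_p\bar p_i^3\Lambda(\lambda\bar p_i),\qquad\Lambda(u)=\int_0^1(1-v)(1-e^{-uv})\,dv.$$
On $\mathbb H\setminus\{0\}$ we have $\Re\Lambda>0$, with $\Lambda(u)\sim u/6$ at $0$ and $\Lambda\to1/2$ at infinity. Also $\Im\Lambda(u)$ has the sign of $\Im u$, being the integral of a sine against a decreasing weight. So all the terms of $\alpha_i(\lambda)$ lie in one quadrant, and
\begin{equation}\label{eq:m}
|\alpha_i(\lambda)|\asymp m_i(|\lambda|),\quad|A_i''(\lambda)|\lesssim|\lambda|m_i(|\lambda|),\quad\text{where }m_i(r)=\sum_pN_p\bar p_i^3\min(1,r\bar p_i).
\end{equation}
The functions $m_i$ are concave, and $r\lesssim m_i(r)\to0$ as $r\to0$.

\subsection{The kernel curve}\label{sec:curve}
Let $\eps\ge0$ and $\theta\in\mathbb R$ be small and not both zero. Consider $1-L_\eps$ as a function of $z$ on a small fixed half-disc $\{z\in\mathbb H:|z|\le r_0\}$. On the arc it is close to $-z^{3/2}$, whose argument runs from $\pi/4$ to $7\pi/4$. On the diameter it has positive real part, by Lemma~\ref{lem:first}(c). By the argument principle it has exactly one zero $t(\eps,\theta)$. This zero is simple and has positive real part. It tends to $0$ with $(\eps,\theta)$, since $r_0$ is arbitrary. By \eqref{eq:key},
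\begin{equation}\label{eq:double}
D_\eps=\partial_1D_\eps=\partial_2D_\eps=0\quad\text{at }z=t(\eps,\theta).
\end{equation}
Write $t(\theta)=t(0,\theta)$ and $t(0)=0$. The \textbf{kernel curve} $\Gamma$ is formed by the points
$$(\lambda_1(\theta),\lambda_2(\theta))=\big(t(\theta)/2+i\theta,\ t(\theta)/2-i\theta\big).$$

\begin{lemma}[The curve is almost flat]\label{lem:flat}
The functions $m_i$ are slowly varying at $0$, and $\alpha_i(\lambda)\sim m_i(|\lambda|)/6$ as $\lambda\to0$ in $\mathbb H$. As $\theta\to0$ we have $t(\theta)\sim|\theta|\sqrt{\alpha_i(|\theta|)}$ and $t'(\theta)\to0$. In particular $\Re t(\theta)=|\theta|^{1+o(1)}$.
\end{lemma}

\begin{proof}
By conjugation we may take $\theta>0$. Put $m=m_1(\theta)+m_2(\theta)$. By \eqref{eq:stable}, $t=o(\theta)$. By \eqref{eq:grad} and \eqref{eq:double},
\begin{equation}\label{eq:oncurve}
t^2=-\lambda_i^2\alpha_i(\lambda_i)+O(\theta^3)\quad\text{on }\Gamma,\qquad i=1,2.
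\end{equation}
Hence $|t|\lesssim\theta\sqrt m$. On the segment from $z=0$ to $z=t$ we have $\partial_z^2D=O(|t|+\theta m)$. Since $t$ is a double zero, $|D|\lesssim\theta^3m^{3/2}$ at $z=0$. At that same point, $\Re(1-L)=\E[1-\cos\theta\bk^\perp]\gtrsim\theta^2$, so $|D|\gtrsim\theta^4$. Therefore $m\gtrsim\theta^{2/3}$. The error in \eqref{eq:oncurve} is thus negligible, and
$$t^2/\theta^2\sim\alpha_1(\lambda_1)\sim\alpha_2(\lambda_2).$$
Now $\alpha_1(\lambda_1)$ lies in the first quadrant and $\alpha_2(\lambda_2)$ in the fourth. So both arguments tend to $0$. For $|u|\le1$ and $u$ close in angle to the imaginary axis we have $|\Im\Lambda(u)|\gtrsim|u|$. With $r=|\lambda_i(\theta)|$ this gives
$$rm_i'(r)=\sum_{r\bar p_i<1}N_p\bar p_i^3\,r\bar p_i\lesssim|\Im\alpha_i(\lambda_i)|=o(m_i(r)).$$
So $m_i$ is slowly varying. The same estimate at $r/C$ shows that, for fixed $C$, the terms with $r\bar p_i<C$ contribute $o(m_i(r))$. As $\Lambda\to1/2$, we get $\alpha_i\sim m_i/6$, and then the equivalent of $t$.

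Finally, differentiating $\partial_1D=0$ along $\Gamma$ gives
$$t'=-2i\,\frac{\partial_1^2D-\partial_1\partial_2D}{\partial_1^2D+\partial_1\partial_2D}=\frac{O(\theta m)}{12t+O(\theta m)}=O(\sqrt m).\qedhere$$
\end{proof}

For a function $J$ on $\Gamma$, we write $J=\tO(\theta^a)$ when $|J|+|\theta\,dJ/d\theta|\le|\theta|^{a-o(1)}$. Exponents add under products, and $t^{\pm1}=\tO(\theta^{\pm1})$. Suppose that a function is holomorphic in the interior of $\mathbb H^2$ near $0$ and is $O(|\lambda|^a(\min_i\Re\lambda_i)^{-b})$ there, with $a,b\ge0$. By Cauchy's estimate and Lemma~\ref{lem:flat}, its restriction to $\Gamma$ is $\tO(\theta^{a-b})$. We apply this without comment to the holomorphic error terms below.

\subsection{The gluing lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Let $f_1,f_2$ be holomorphic in $\{\Re\lambda>0\}$ near $0$. Suppose that, for some $a<1$, we have $f_i(\lambda)=O(|\lambda|^{-a})$ at the points $\lambda=\lambda_i(\theta)+r$ with $r\ge0$. Suppose also that
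$$J:=f_1(\lambda_1)-f_2(\lambda_2)=\tO(\theta^\delta)\quad\text{on }\Gamma,\qquad0<\delta\le1.$$
Then there is $c_0\in\mathbb C$ such that $f_i(r)=c_0+O(r^{\delta'})$ as $r\downarrow0$, for $i=1,2$ and every $\delta'<\delta$.
\end{lemma}

We use the following classical facts on the Beltrami equation \cite[Chapters 3 and 5]{AIM}. Fix $q>2$. Let $\mu$ and $h\in L^q(\mathbb C)$ be compactly supported, with $\|\mu\|_\infty$ small enough in terms of $q$. Then $\bar\partial g=\mu\,\partial g+h$ has a solution in $W^{1,q}_{\rm loc}$, which is therefore $(1-2/q)$-H\"older. The homogeneous equation has a homeomorphic solution $\chi$ with $\chi(0)=0$. Both $\chi$ and $\chi^{-1}$ are locally H\"older, with exponent $\upsilon=(1-\|\mu\|_\infty)/(1+\|\mu\|_\infty)$. Every $W^{1,2}_{\rm loc}$ solution of the homogeneous equation on an open set is a holomorphic function of $\chi$.

\begin{proof}
For small $\zeta=r+i\theta\ne0$ put
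$$g(\zeta)=\begin{cases}f_1(\zeta+t(\theta)/2)&\text{if }r\ge0,\\ f_2(-\zeta+t(\theta)/2)+J(\theta)(1-|r/\theta|)_+&\text{if }r\le0.\end{cases}$$
The two formulas agree when $r=0$. So $g$ is locally Lipschitz away from $0$, and $g=O(|\zeta|^{-a})$, where we may assume $a>0$. It satisfies $\bar\partial g=\mu\,\partial g+h$, with $|\mu|\lesssim|t'(\theta)|$ and $|h|\le|\zeta|^{\delta-1-o(1)}$.

Given $\delta'\in(0,\delta)$, define $q$ by $1-2/q=\delta'$. Then $h\in L^q$. Restrict to a small disc, and extend $\mu$ and $h$ by zero. By Lemma~\ref{lem:flat}, $\|\mu\|_\infty$ is as small as we wish, and we arrange that $\upsilon>\max(a,\delta')$. Then $g=g_0+H\circ\chi$, where $g_0$ is $\delta'$-H\"older and $H$ is holomorphic in a punctured neighbourhood of $0$. Since $H(u)=O(|u|^{-a/\upsilon})$, the singularity of $H$ is removable. Thus $g(\zeta)=c_0+O(|\zeta|^{\delta'})$. It remains to take $\theta=0$.
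\end{proof}

\subsection{Identifying $\alpha_i$}
Put $\omega_i(\lambda)=\lambda\sqrt{\alpha_i(\lambda)}$. By \eqref{eq:oncurve}, on the part of $\Gamma$ where $\pm\theta>0$,
\begin{equation}\label{eq:omega}
\omega_1=\pm it\,(1+\tO(\theta)),\qquad\omega_2=\mp it\,(1+\tO(\theta)).
\end{equation}

\begin{proposition}[The logarithm]\label{prop:log}
As $\lambda\to0$ in $\mathbb H$, we have $\sqrt{\alpha_i(\lambda)}\sim\pi/\log(1/|\lambda|)$.
\end{proposition}

\begin{proof}
We have $\alpha_i^{-1/2}=\lambda_i/\omega_i$, and $\lambda_1+\lambda_2=t$ on $\Gamma$. So \eqref{eq:omega} gives, with principal logarithms,
$$\alpha_1^{-1/2}-\alpha_2^{-1/2}=\mp i+\tO(\theta),\qquad\log\omega_1-\log\omega_2=\pm i\pi+\tO(\theta).$$
Lemma~\ref{lem:glue} therefore applies to $f_i=\pi\alpha_i^{-1/2}+\log\omega_i$, and shows that $f_i(r)$ is bounded. By slow variation, $\log\omega_i(r)\sim\log r$. This proves the claim for real $\lambda$, and Lemma~\ref{lem:flat} extends it to $\mathbb H$.
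\end{proof}

\section{Volume, scaling limit and Green function}
We now bring in the size variable $x$. The gluing lemma is used twice more, for pointed trees and for a harmonic function.

\subsection{Pointed partition functions}
The column of $\cL$ with index $q$ has sum $1-\mathrm k(q)$, where $\mathrm k(q)=\sum_{s\not\le q}Q_s(1,1,1)$. By telescoping,
\begin{equation}\label{eq:exit}
\sum_q\mathrm k(q)\sum_{m\ge0}(\cL^mf)(q)\le\|f\|\qquad\text{for }f\ge0.
\end{equation}
Since $N_{n,p}=2P_{ff}(\bo)\,\mathrm k(p)W_{n,p}$, formula \eqref{eq:pointed} gives $\sum nN_{n,p}<\infty$. Put $\mu_i(n,p)=n\bar p_iN_{n,p}$.

\begin{lemma}[Pointed boundary weights]\label{lem:beta}
The measures $\mu_i$ are finite, and $\dot D$ and $\partial_i\dot D$ vanish at $(\eps,\lambda)=0$. There is $\mathfrak b>0$ such that $\mu_i(\bar p_i>R)\sim\mathfrak b/\log R$ for $i=1,2$.
\end{lemma}

\begin{proof}
The series $B_s$ are Lipschitz in $x\le1$. For small real $\lambda_1,\lambda_2>0$ we have $P_f=L-1\ne0$, so $F$ is locally an analytic function of $(x,y,B)$. Hence, at $x=1$, the series $\dot F$ converges in the interior of $\mathbb H^2$. There $\dot D=2S\dot S$. So $\dot D$ vanishes on $\Gamma$, and by continuity at $0$.

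For real $\lambda$ we have $\dot L\ge L\ge1$ and $|\dot U|\lesssim\dot L$, so
\begin{equation}\label{eq:dotpos}
\dot D\sim2(L-1)\dot L\gtrsim z^{3/2}.
\end{equation}
By \eqref{eq:split}, $\dot D(\lambda)=\dot N(\lambda)-\dot N(0)+O(|\lambda|)$. Thus $\dot N(0)-\dot N(\lambda)\lesssim|\lambda|$, and the $\mu_i$ are finite.

Using \eqref{eq:split} and \eqref{eq:strip} again, we get $\dot D=\lambda_1\beta_1(\lambda_1)+\lambda_2\beta_2(\lambda_2)+O(|\lambda|^2)$, where
$$\beta_i(\lambda)=\partial_i\dot D(0)+\sum_{n,p}\mu_i(n,p)\,\frac{e^{-\lambda\bar p_i}-1+\lambda\bar p_i}{\lambda\bar p_i}.$$
By \eqref{eq:omega}, Lemma~\ref{lem:glue} applies with $\delta=1$ to $f_i=\lambda\beta_i/\omega_i$. It gives $\beta_i(r)=(c_0+O(r^{3/4}))\sqrt{\alpha_i(r)}$, and so $\partial_i\dot D(0)=0$. By \eqref{eq:dotpos}, $\beta_1(r)+\beta_2(r)\gtrsim r^{1/2}$, which forces $c_0>0$. Hence $\beta_i(r)\sim\mathfrak b/\log(1/r)$ with $\mathfrak b=\pi c_0$.

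The function $(e^{-u}-1+u)/u$ lies between $(1-1/u)_+$ and $\min(1,u)$. Taking $r=R^{-1\pm\eta}$ and then letting $\eta\to0$ gives the tail of $\mu_i$.
\end{proof}

\begin{lemma}[Effect of the size variable]\label{lem:mixed}
If $\eps=R^{-2+o(1)}$ is real and $\lambda\in\mathbb H^2$ satisfies $|\lambda|\le R^{-1+o(1)}$, then $\partial_i\dot D_\eps(\lambda)\sim\mathfrak b/\log R$.
\end{lemma}

\begin{proof}
Since $\partial_i\dot D_\eps$ is bounded, we have $\partial_zD_\eps=3z^2(1+o(1))+O(\eps)$ when $\theta=0$. By \eqref{eq:double}, $t(\eps,0)=O(\sqrt\eps)$, and then $D_\eps(0)=O(\eps^{3/2})$. On the other hand, \eqref{eq:split} and $\dot D(0)=0$ give
$$D_\eps(0)=\sum N_{n,p}(e^{-\eps n}-1+\eps n)+O(\eps^2).$$
Therefore $\sum nN_{n,p}\min(1,\eps n)\lesssim\sqrt\eps$. It follows that $B_s$, $\partial_iB_s$ and $\dot B_s$ are within $O(|\lambda|+\sqrt\eps)$ of their critical values. By \eqref{eq:split} and Lemma~\ref{lem:beta},
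$$\partial_i\dot D_\eps(\lambda)=\sum\mu_i(n,p)\big(1-e^{-\eps n-\lambda\cdot\bar p}\big)+O(|\lambda|+\sqrt\eps).$$
Fix a small $\eta>0$. The terms with $\bar p_i\le R^{1-\eta}$ contribute $O(R^{1-\eta}(\sqrt\eps+|\lambda|))$. Those with $R^{1-\eta}<\bar p_i\le R^{1+\eta}$ contribute $O(\eta/\log R)$. The others contribute $\mu_i(\bar p_i>R^{1+\eta})$, up to an error of at most
$$\eps^{-1}\sum_{\bar p_i>R^{1+\eta}}\bar p_iN_p\lesssim\eps^{-1}R^{-2-2\eta},$$
by Proposition~\ref{prop:drift}. We conclude by letting $\eta\to0$.
\end{proof}

\subsection{Scaling limit: proof of Theorem~\ref{thm:walk}}
We use the rescaled variables defined by
\begin{equation}\label{eq:scale}
\eps=\sigma_Rw,\qquad z=\frac ZR,\qquad\theta=\frac{\log R}{\pi R}\,\Theta,\qquad\text{and we put }\Xi=(Z,\Theta).
\end{equation}
First, $\Re\psi>0$ whenever $\Re w\ge0$, $Z=-iY$ is imaginary and $(w,\Xi)\neq0$. This is clear if $\tau=0$. Otherwise $|\arg\tau|\le\pi/4$, and by scaling and conjugation we may take $\tau=1+ib$ with $0\le b\le1$. Then
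$$\arg\psi=\arctan(b+Y)+\tfrac12\arctan(b-Y/2)$$
increases with $b$. At $b=0$ its two terms have opposite signs, so it exceeds $-\pi/2$. At $b=1$ it is less than $\pi/2$, as one sees by bounding each term on the four intervals cut out by $Y=0,1,2$.

Now fix $w>0$ and $\Theta\in\mathbb R$. Integrate Lemma~\ref{lem:mixed} over $[\eps/\log^2R,\eps]$, and use the boundedness of $\partial_i\dot D$ on the remaining interval. For $|z|\le R^{-1+o(1)}$ we obtain
$$\partial_zD_\eps=3z^2+\tfrac32\sum_i\lambda_i^2\alpha_i(\lambda_i)-(3w+o(1))R^{-2}.$$
Consider $t=t(\eps,\theta)$. By \eqref{eq:grad} and \eqref{eq:double}, $|t|^2\lesssim\theta^2+\eps$. So the last display applies at $z=t$, and with Proposition~\ref{prop:log} it gives $t=O(1/R)$. It also gives $R^2\partial_zD_\eps\to3(Z^2-\tau^2)$, uniformly for bounded $Z\in\mathbb H$. Hence $Rt\to\tau$. Integrating from $t$, we find
$$R^3D_\eps\to(Z-\tau)^2(Z+2\tau).$$
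For imaginary $Z$ we have $\Re(1-L_\eps)\ge0$, so \eqref{eq:key} yields
\begin{equation}\label{eq:limit}
R^{3/2}(1-L_\eps(\lambda))\to\psi(w,Z,\Theta).
\end{equation}
Since $\psi$ is continuous and vanishes at $0$, the continuity theorem for Fourier--Laplace transforms proves Theorem~\ref{thm:walk}. \qed

\medskip
Convergence in law implies in turn that \eqref{eq:limit} holds locally uniformly for $\Re w\ge0$, $Z\in i\mathbb R$ and $\Theta\in\mathbb R$. We deduce a global bound. Parametrize the torus $|y_1|=|y_2|=1$ by the fundamental domain of $\lambda$ centered at $0$. Then
\begin{equation}\label{eq:gap}
1-|L_\eps(\lambda)|\gtrsim R^{-3/2}(1+|\Xi|)^{3/2}\qquad\text{if }\Re\eps\ge0\text{ and }\sigma_R\le|\eps|\le1.
\end{equation}
Indeed, if $(\eps,\lambda)$ is small, choose $R'\le R$ for which the variables \eqref{eq:scale} at scale $R'$ have maximum modulus $1$. Then $1-|L_\eps|\gtrsim R'^{-3/2}$ and $1+|\Xi|\lesssim R/R'$. If $(\eps,\lambda)$ is not small, use Lemma~\ref{lem:first}(c).

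\subsection{A harmonic function}
By \eqref{eq:trans}, $\cL$ is the transition matrix of a killed walk with steps $-\bk$. This walk is always killed when it leaves $\N^2$, and never when it lands in $(K,K)+\N^2$. We call $\underline p=\min(\bar p_1,\bar p_2)$ the \textbf{level} of $p$.

By Theorem~\ref{thm:walk}, both rescaled coordinates of the unkilled walk converge to one and the same spectrally negative $3/2$-stable process. Started from $1$, this process leaves $(0,2)$ through $2$ with probability $2^{-1/2}$, see \cite[Chapter VII]{Ber}. We record three consequences for the killed walk, as $R\to\infty$.
\begin{itemize}
\item From level at least $R$, it reaches level $2R$ with probability at least $2^{-1/2}-o(1)$. So from $0$ it reaches level $R$ with probability at least $R^{-1/2-o(1)}$.
\item From level at least $R$, it survives $R^{3/2}$ steps with probability at least $c$.
\item From any point, the expected time until it dies or reaches level $R$ is $O(R^{3/2})$.
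\end{itemize}

\begin{proposition}[Harmonic function]\label{prop:V}
There is a non-decreasing function $V$ on $\N^2$ with $V(0)=1$ and $\cL V=V$, and a constant $C>0$, such that uniformly for $|p|=O(R)$,
$$V(p)=C\sqrt R\,\log R\,\Big(\sqrt{\underline p/R}+o(1)\Big).$$
\end{proposition}

\begin{proof}
For $\eps>0$, the function $h_\eps(p)=\sum_{m,q}\cL_\eps^m(p,q)$ is finite, and it is non-decreasing by \eqref{eq:trans}. The first two items give $h_\eps(0)\to\infty$ as $\eps\to0$. By connectivity and monotonicity, $h_\eps(p)/h_\eps(0)$ is bounded for each $p$. Let $V$ be a subsequential limit of these ratios. The rows of $\cL$ have finite support, so $\cL V=V$. The first item and optional stopping give $V(p)\le|p|^{1/2+o(1)}$.

Put $\widehat V=\sum_pV(p)y^p$. The equation $\cL V=V$ reads
$$(L-1)\widehat V=\sum_sQ_sy^{-s}\sum_{p\not\ge s}V(p)y^p=v_1(\lambda_1)+v_2(\lambda_2)+O\Big(|\lambda|(\min_i\Re\lambda_i)^{-3/2-o(1)}\Big).$$
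Here $v_1(\lambda)=\sum_sQ_s(1,1,1)\sum_{p:\,p_2<s_2}V(p)e^{-\lambda\bar p_1}$, and $v_2$ is defined symmetrically. We used that the $Q_s$ are Lipschitz in $\lambda$.

The left-hand side vanishes on $\Gamma$. By \eqref{eq:omega}, Lemma~\ref{lem:glue} applies to $f_i=v_i\omega_i$, with $a=2/3$ and $\delta=1/2$. So $v_i(r)\omega_i(r)=c_0+O(r^{1/4})$. As $V\ge1$ we have $v_i(r)\gtrsim1/r$, which forces $c_0>0$. By Proposition~\ref{prop:log} and \eqref{eq:stable}, for fixed $\lambda_1,\lambda_2>0$,
$$\widehat V(\lambda/R)\sim\frac{c_0}\pi\,R^{5/2}\log R\ \frac{(\lambda_1+\lambda_2)^{-1/2}}{\lambda_1\lambda_2}.$$
Up to a constant, the last fraction is the Laplace transform of $\sqrt{\min(u_1,u_2)}$. The continuity theorem gives vague convergence of the rescaled $V$. Monotonicity makes this convergence locally uniform.
\end{proof}

\subsection{The Green function from the corner}
Put $G_\eps=(1-\cL_\eps)^{-1}$, and
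$$u_R=G_{\sigma_R}(0,\cdot),\qquad\Sigma_R=\|u_R\|,\qquad d_R=1-L_{\sigma_R}(0)\sim\sqrt2\,R^{-3/2}.$$
Note that $\|\cL-\cL_{\sigma_R}\|\le d_R$. For a row vector $u$ we write $\hat u=\sum_pu(p)y^{-p}$. If $f\ge0$ is a row vector, then on the torus
\begin{equation}\label{eq:balance}
(1-L_{\sigma_R})\,\widehat{fG_{\sigma_R}}=\hat f-\hat H,
\end{equation}
where $H\ge0$ records the landing points of the steps suppressed in \eqref{eq:trans}. It is supported on $\{\min(q_1,q_2)<K\}$. Taking $y=(1,1)$ shows that $\|H\|\le\|f\|$. There is a similar identity for column vectors.

Fix a large $r_0$. To a point $y$ of the torus we attach the \textbf{local scale} $r=\max(r_0,R/(1+|\Xi|))$. By \eqref{eq:gap} and linearity, for every $f\in\ell^1$,
\begin{equation}\label{eq:fourier}
|\widehat{fG_{\sigma_R}}(y)|+|(G_{\sigma_R}f)(y)|\lesssim r^{3/2}\|f\|.
\end{equation}

\begin{proposition}[Green function]\label{prop:green}
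There is $C>0$ such that, for each fixed $\Xi$,
$$\hat u_R\sim\frac{CR}{\log R}\cdot\frac1{\tau-Z},\qquad\tau=\sqrt{1+\Theta^2}.$$
\end{proposition}

\begin{proof}
\textsc{Tightness.} Take $f=\delta_0$ in \eqref{eq:balance}. The real part of $1-\hat H$ is at least its value $d_R\Sigma_R$ at $\lambda=0$. Hence
$$1-\Re\hat u_R/\Sigma_R\le|L_{\sigma_R}(\lambda)-L_{\sigma_R}(0)|/d_R.$$
By \eqref{eq:limit}, the laws of $(p^\parallel/R,\ p^\perp\log R/(\pi R))$ under $u_R/\Sigma_R$ are tight.

Next, $\partial_iL_{\sigma_R}(0)=\E[\bar\bk_i(1-e^{-\sigma_R\mathbf n})]$ is at least $-Cd_R$. By convexity on $[0,1/R]$ and \eqref{eq:stable}, it is at most $CR^{-1/2}$. Also $\E|e^{-i\xi\bar\bk_i}-1+i\xi\bar\bk_i|\lesssim|\xi|^{3/2}$, again by \eqref{eq:stable}. So the right-hand side of the last display is $O(R|\lambda|)$ for $|\lambda|\le1/R$ on either axis. The usual truncation inequality gives
\begin{equation}\label{eq:tail}
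u_R(|p|>AR)\lesssim\Sigma_R/A\qquad(A\ge1).
\end{equation}

\textsc{Order of magnitude.} By Proposition~\ref{prop:V} and optional stopping, the walk from $0$ reaches level $2^j$ with probability $O(2^{-j/2}/j)$. It then needs a mean time $O(2^{3j/2})$ to die or to reach level $2^{j+1}$. From any point, the mean lifetime under $\cL_{\sigma_R}$ is at most $1/d_R$. Summing over $2^j\le R$ gives $\Sigma_R\lesssim R/\log R$.

For the converse, note that $\cL_{\sigma_R}^mV(0)\le(1-d_R)^mV(mK,mK)\to0$. Hence
\begin{equation}\label{eq:norm}
1=V(0)=\sum_pu_R(p)\,\big((\cL-\cL_{\sigma_R})V\big)(p).
\end{equation}
The last factor is at most $d_RV(p+(K,K))\lesssim R^{-1}\log R\,(1+|p|/R)^{2/3}$. With \eqref{eq:tail} we get $\Sigma_R\asymp R/\log R$. The resolvent identity $u_R=u_r+u_r(\cL_{\sigma_R}-\cL_{\sigma_r})G_{\sigma_R}$ and \eqref{eq:fourier} then give
\begin{equation}\label{eq:udecay}
|\hat u_R(y)|\lesssim r/\log r.
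\end{equation}

\textsc{Shape.} We use a Wiener--Hopf argument. Let $\hat u$ be a subsequential limit of $\hat u_R/\Sigma_R$. As $p^\parallel\ge0$, it extends boundedly and holomorphically to $\Re Z<0$. By \eqref{eq:balance},
$$\Psi_R:=1+\sum_q\frac{H(q)}{d_R\Sigma_R}(1-y^{-q})\ \longrightarrow\ \Psi:=\frac{\psi(1,\cdot)\,\hat u}{\sqrt2}.$$
So $\Psi-1$ is a continuous limit of L\'evy exponents. It is therefore a L\'evy exponent, whose L\'evy measure is the vague limit of theirs away from $0$, see \cite[Chapter 15]{Kal}. On the support of $H$ we have $q^\parallel\le|q^\perp|/2+C$, and $q^\perp$ is measured on the scale $R/\log R=o(R)$. The limiting L\'evy measure thus lives on $\{q^\parallel\le0\}$. It follows that $\Psi$ extends holomorphically to $\Re Z>0$, with growth $O(1+|Z|^2)$.

Both extensions are continuous up to the imaginary axis. By Morera's theorem,
$$(\tau-Z)\hat u=\sqrt2\,\Psi/\sqrt{Z+2\tau}$$
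is an entire function of $Z$ with polynomial growth. By \eqref{eq:udecay} it is $o(|Z|)$ on the imaginary axis. So it is a constant $b(\Theta)$, and $b(0)=1$. The Cauchy--Schwarz inequality, applied to $\Psi_R$, gives in the limit
$$|\Psi(Z,\Theta)-\Psi(Z,0)-\Psi(0,\Theta)+1|\le2\sqrt{|\Psi(Z,0)|\,|\Psi(0,\Theta)|}.$$
As $Z\to i\infty$ this reads $(b(\Theta)-1)\sqrt Z=O(|Z|^{1/4})$. Hence $b\equiv1$ and $\hat u_R/\Sigma_R\to1/(\tau-Z)$.

\textsc{The constant.} Under $u_R/\Sigma_R$, the variable $p^\parallel/R$ converges in law to an exponential variable $X$. Bias the law of $\bk$ by $(1-e^{-\sigma_R\mathbf n})/d_R$. By \eqref{eq:limit}, its rescaled Fourier transform tends to the continuous function $(\psi(1,\cdot)-\psi(0,\cdot))/\sqrt2$. So under this law $\bk^\parallel/R$ converges to some $Y\ge0$, which we take independent of $X$. Both perpendicular components are $o(R)$. The steps suppressed in \eqref{eq:trans} land where the rescaled $V$ is negligible. By \eqref{eq:tail} and Proposition~\ref{prop:V}, we can pass to the limit in \eqref{eq:norm}:
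$$1\sim C\,\Sigma_R\,d_R\sqrt R\,\log R\ \E\big[(X-Y)_+^{1/2}\big].$$
The expectation is finite and positive, so $\Sigma_R\log R/R$ converges.
\end{proof}

\section{Proofs of the main results}
It remains to continue $F$ beyond its disc of convergence and to compute $\dddot W_0$ by Parseval's formula. We then treat case (B) and Proposition~\ref{prop:occur}.

\subsection{The universal case: proof of Theorem~\ref{thm:main}(A)}\label{sec:proofA}
Put $M_R=\sqrt R/\log R$, so that $R^{3/2}M_R\asymp1/\sigma_R$.

\begin{lemma}[Beyond the disc]\label{lem:delta}
The map $x\mapsto F(x,\cdot)\in\ell^1$ extends holomorphically near every point $x\ne1$ of the unit circle, and to a sector $\{0<|\eps|<\eps_0,\ |\arg\eps|<\pi/2+\eta\}$. In this sector, if $\sigma_R=|\eps|$, then
\begin{equation}\label{eq:bounds}
\|G_\eps\|\lesssim R^{3/2},\qquad\|F_\eps-F\|+\|\cL_\eps-\cL\|\lesssim R^{-3/2},\qquad\|\dot F_\eps\|\lesssim M_R.
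\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\Re\eps\ge0$. Let $R'=AR$ and $m=\lfloor R'^{3/2}\rfloor$, with $A$ large. Apply \eqref{eq:gap} at the scales $R$ and $R'$, and use Fourier inversion. Every coefficient of the Laurent series $L_\eps^m$ is then $O(e^{-cA^{3/2}}R'^{-2}\log R')$. By Theorem~\ref{thm:walk}, a set of $O(R'^2/\log R')$ points carries all but $1/4$ of the mass of $L^m$. Since $L^m$ dominates $L_\eps^m$ coefficientwise, we get $\|L_\eps^m\|\le1/2$ for a suitable fixed $A$.

Consider a row or a column of $\cL^m$, and let $1-j$ be its sum. The corresponding line of $\cL_\eps^m$ has norm at most $1-j$. By \eqref{eq:trans}, it differs from the coefficient sequence of $L_\eps^m$ by at most $j$ in norm. So its norm is at most $\min(1-j,\frac12+j)\le\frac34$. This gives $\|G_\eps\|\le4m\lesssim R^{3/2}$.

The second bound in \eqref{eq:bounds} follows from $|1-e^{-\eps n}|\lesssim1-e^{-|\eps|n}$ and the domination in Lemma~\ref{lem:first}(a). By convexity, $\|\dot F_{\sigma_R}\|\le\|F-F_{\sigma_R}\|/\sigma_R\lesssim M_R$. The third bound then follows from the identity
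\begin{equation}\label{eq:resolv}
\dot F_\eps=\dot F_\sigma+G_\eps\big[(\cL_\eps-\cL_\sigma)\dot F_\sigma+F_\eps-F_\sigma\big],
\end{equation}
taken at $\sigma=\sigma_R$.

Lemma~\ref{lem:cont} now continues $F$ to a disc of radius $c|\eps|$ around each small imaginary $\eps$. These continuations agree with $F$ by local uniqueness, and hence with each other. On such a disc $F_\eps$ and $\cL_\eps$ vary by $O(cR^{-3/2})$, so \eqref{eq:bounds} persists when $c$ is small.

Finally let $|x|=1$ and $x\ne1$. By Lemma~\ref{lem:first}(c), the coefficients of $L_\eps^m$ decay exponentially in $m$. The argument above shows again that $G_\eps$ is bounded, and Lemma~\ref{lem:cont} applies.
\end{proof}

Let $\eps$ be in the sector, with $\sigma_R=|\eps|$, and drop it from the notation for $F$. Differentiating $F=x\cQ(F)$ gives $\ddot F=G_\eps g_2$ and $\dddot F=G_\eps g_3$, where
\begin{align*}
g_2&=x\cQ''(\dot F,\dot F)+2\cL_\eps\dot F+F,\\
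g_3&=3x\cQ''(\dot F,\ddot F)+x\cQ'''(\dot F,\dot F,\dot F)+3x\cQ''(\dot F,\dot F)+3\cL_\eps\ddot F+3\cL_\eps\dot F+F.
\end{align*}
With $u=G_\eps(0,\cdot)$, Parseval's formula reads
\begin{equation}\label{eq:parseval}
\dddot W_0=\sum_pu(p)g_3(p)=C\,\frac{\log R}{R^2}\int\hat u\,g_3\,|dZ|\,d\Theta,
\end{equation}
where the integral is over the rescaled torus.

\medskip
\textsc{Domination.} By the resolvent identity and \eqref{eq:bounds}, $G_\eps$ is the product of $G_{\sigma_R}$ with a matrix of norm $O(1)$, on either side. So \eqref{eq:fourier} holds for $G_\eps$. For the same reason, \eqref{eq:exit} gives
\begin{equation}\label{eq:shift}
\Delta^sG_\eps f=y^{-s}G_\eps f+O(\|f\|)\quad\text{on the torus.}
\end{equation}
Let $r$ be the local scale of $y$. As in \eqref{eq:udecay}, $|\hat u|\lesssim r/\log r$. Taking $\sigma=\sigma_r$ in \eqref{eq:resolv} gives $|\Delta^s\dot F(y)|\lesssim M_r$. Since $\|g_2\|\lesssim M_R^2$, we also have $|\Delta^s\ddot F(y)|\lesssim M_R^2r^{3/2}$. Therefore
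$$|\hat u\,g_3|\lesssim M_R^2\,\frac{r^3}{\log^2r}\lesssim\frac{R^4}{\log^4R}\,(1+|\Xi|)^{-5/2}.$$
The last factor is integrable on the plane. So throughout the sector,
\begin{equation}\label{eq:upper}
|\dddot W_0|\lesssim\frac{R^2}{\log^3R}\asymp\frac1{|\eps|\log^2|\eps|}.
\end{equation}

\textsc{Limit.} Since $P_{ff}(\bo)\ne0$, the relation $P_f=L-1$ expresses $F$ analytically in terms of $(x,y,B,L)$. Recall that $B$ is Lipschitz in $x$. For fixed $\Xi$, \eqref{eq:limit} therefore gives
$$R^{3/2}\big(F_{\sigma_Rw}-F_0\big)(y)\to-\big(\psi(w,\Xi)-\psi(0,\Xi)\big)/P_{ff}(\bo),$$
locally uniformly in $\Re w>0$. By Cauchy's formula we may differentiate in $w$.

Take $\eps=\sigma_R$ real. By \eqref{eq:shift} and the bounds above, only the first term of $g_3$ contributes at leading order, and
$$R^3\sigma_R^3\,g_3\to-\frac{3\,\partial_w\psi\,\partial_w^2\psi}{P_{ff}(\bo)}=\frac{27}{8P_{ff}(\bo)}\cdot\frac1{\tau(Z+2\tau)^2},$$
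because $\partial_w\psi=\frac32(Z+2\tau)^{-1/2}$. By Proposition~\ref{prop:green} and dominated convergence, the integral in \eqref{eq:parseval} is equivalent to a positive multiple of $R^4\log^{-4}R$ times
$$\iint\frac{|dZ|\,d\Theta}{\tau(\tau-Z)(Z+2\tau)^2}=\frac{2\pi}9\int_{\mathbb R}\frac{d\Theta}{(1+\Theta^2)^{3/2}}=\frac{4\pi}9.$$
So for some $C>0$, as $\eps\downarrow0$,
\begin{equation}\label{eq:sing}
\dddot W_0=\sum_nn^3a_nx^n\sim\frac C{\eps\log^2(1/\eps)}.
\end{equation}
By \eqref{eq:upper}, the functions $w\mapsto\sigma\log^2\sigma\cdot\dddot W_0(e^{-\sigma w})$ are locally bounded as $\sigma\to0$. Vitali's theorem then extends \eqref{eq:sing} to $|\arg\eps|\le\pi/2+\eta/2$. By Lemma~\ref{lem:delta}, the transfer theorem \cite[Theorems VI.2 and VI.3]{FS} applies. It gives $n^3a_n\sim C/\log^2n$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:Dfinite}]
We use the same arithmetic input as \cite{BRS}. For some integer $d\ge1$, all the $d^na_n$ are integers. If $W_0$ were D-finite it would thus be a $G$-function. By the theorems of Chudnovsky and Katz \cite{And}, its minimal differential equation would have only regular singularities, with rational exponents. Then $\dddot W_0\sim c\,\eps^a\log^j(1/\eps)$ with $j\in\N$, which contradicts \eqref{eq:sing}.
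\end{proof}

\subsection{The cone case: proof of Theorem~\ref{thm:main}(B)}
Suppose that $\E|\bk|^2<\infty$. By Lemma~\ref{lem:first}, $\sum|p|^2W_p<\infty$ and the covariance of $\bk$ is non-degenerate. Choose linear coordinates in which this covariance is the identity. In the associated polar coordinates $(r,\phi)$, the quadrant is the cone $|\phi|\le\pi/(2\kappa)$. Put $\mathcal A_R=\{R\le r\le2R,\ |\phi|\le\pi/(4\kappa)\}$. In this section $|p|=|p_1|+|p_2|$.

\medskip
\textsc{Lower bound.} Call a step from $p$ to $p-k$ \emph{small} if $|k|\le|p|/3$ and $|p|$ exceeds a large constant. In a small step, the marked child has a strictly larger flux than its siblings, whose fluxes have norm at most $|k|+C$. So in a given tree, all paths of small steps from the root follow one branch, the locally largest branch of \cite{CC}. Consequently, for any stopping time $T$ of the killed walk $(X_j)$,
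\begin{equation}\label{eq:ll}
W_p\ge\E_p\big[W_{X_T};\ \text{alive at }T<\infty,\text{ all steps small}\big],
\end{equation}
and the trees counted on the right have more than $T$ vertices.

Fix a large $A$. Brownian motion goes from $\mathcal A_1$ to $\mathcal A_A$, staying in the part $\{1/2<r<4A\}$ of the cone, with probability at least $cA^{-\kappa}$. The same holds from $\mathcal A_A$ to $\mathcal A_1$. This is seen by mapping the domain to a rectangle with the logarithm. By Donsker's theorem, the same bounds hold for the killed walk with small steps between $\mathcal A_R$ and $\mathcal A_{AR}$, once $R$ is large.

We chain these estimates and then let $A\to\infty$. Going inwards, \eqref{eq:ll} gives $W_p\ge R^{-\kappa-o(1)}$ on $\mathcal A_R$. Since $\sum|p|^2W_p<\infty$, we must have $\kappa\ge4$, that is, $\varrho\le-1/\sqrt2$.

Now go outwards from a fixed large $p$ to $\mathcal A_R$, and run for $R^2$ further steps, ending in $\mathcal A_R$. The trees with root flux $p$ and at least $R^2$ vertices therefore weigh at least $R^{-2\kappa-o(1)}$. By connectivity, $W_0$ dominates a monomial times $W_p$. Hence $\sum_{m\ge n}a_m\ge n^{-\kappa-o(1)}$.

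\medskip
\textsc{Upper bound.} Fix $0<a<a'<\kappa$ and consider the classical Lyapunov functions $h_\pm=r^{\pm a}\cos(a'\phi)$, see \cite{MPW}. They are comparable to $r^{\pm a}$ on a slightly larger cone, and their Laplacians there are at most $-cr^{\pm a-2}$. Apply Taylor's formula to the steps with $|k|\le\eta|p|$, where $\eta$ is small. The other steps have probability $o(|p|^{-2})$. For $|p|$ larger than some $r_0$ we get
$$\cL h_+\le h_+\qquad\text{and}\qquad\cL^\flat h_-\le h_-,$$
where $\cL^\flat$ retains only the transitions with $|q|\ge c|p|$.

A vertex of large flux $p$ has a child whose flux satisfies $|q|\ge c|p|$, if $c$ is small. So $W\le\cL^\flat W$ for $|p|>r_0$. For large $C$, the function $h=(W-Ch_-)_+$ vanishes on $\{|p|\le r_0\}$, and it satisfies $h\le\cL h$. Then $h\le\cL^mW$ for all $m$. This tends to $0$, because $W$ is bounded and the walk is killed almost surely. Hence $W_p\lesssim|p|^{-a}$.

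The walk from $0$ visits $\{|p|\le r_0\}$ a number of times with finite mean. Using $h_+$, it therefore leaves $\{|p|\le R\}$ alive with probability $O(R^{-a})$. Sum over the first vertex with $|p|>R$ on each branch. The trees with root flux $0$ which contain such a vertex weigh $O(R^{-2a})$.

Let $F^R$ count the trees in which all fluxes satisfy $|p|\le R$. It is the least non-negative solution of \eqref{eq:main} with $\cQ$ truncated to this set. We apply Lemma~\ref{lem:cont} to the truncated equation at $x_0=1$. The columns of $\cL$ define a killed walk with steps $+\bk$. Its mean exit time from $\{|p|\le R\}$ is $O(R^2)$, so we can take $T\asymp R^2$.

Along this walk, the non-negative quantity $(q_1+K)(q_2+K)$ has drift $\E[\bk_1\bk_2]<0$, including at the killing step. So the mean lifetime from $q$ is $O(1+|q|^2)$, and $\|GF\|<\infty$. We can therefore take $M\asymp1$. At $x=1+c/R^2$, the iteration in Lemma~\ref{lem:cont} preserves positivity, so its limit dominates $F^R$. Thus $\|F^R(1+c/R^2,\cdot)\|\lesssim1$, and
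$$\sum_{m\ge n}a_m\lesssim R^{-2a}+e^{-cn/R^2}.$$
Take $R=\sqrt n/\log n$ and let $a\uparrow\kappa$. \qed

\subsection{Proof of Proposition~\ref{prop:occur}}
Here we return to the original variables.

\medskip
(i) Consider the sums of terms $x^n\varphi(y_1)\varphi(y_2)$, where $\varphi$ is a Laurent polynomial with non-negative coefficients. This class is stable under sums, products and the operators $\Delta^{(j,j)}$. So it contains $F$ and $L$. By uniqueness, the two coordinates of $y_c$ are equal. Hence $\bk$ is a mixture of i.i.d.\ pairs, and $\E[\bk_1\bk_2]\ge0$. This excludes (B).

\medskip
(ii) Let $Q^{(j)}\to Q$, with the same monomials. The proof of Lemma~\ref{lem:crit} allows $Q$ to vary, so $\liminf x_c^{(j)}\ge x_c$. By Lemma~\ref{lem:first} and Proposition~\ref{prop:drift}, the critical points stay in a compact set, and the critical sequences $(W_py^p)_p$ have bounded mass and first moments.

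Along a subsequence, these sequences converge in $\ell^1$ to a non-negative solution $f$ of the equation for $Q$, at some point $(x,y)$ with $x\ge x_c$. The kernel computed from $f$ equals $1$. Since $f$ dominates $F$, we have $L(x,y)\le1$, and so $(x,y)=(x_c,y_c)$. The two kernels are then equal, which forces $\Delta^sf=\Delta^sF$ for some $s$. The inequality $f-F\ge\cL(f-F)$ and connectivity extend this to all $s$. So $f=F$.

The constants in \eqref{eq:third} are therefore uniform in $j$, and the series $B_s$ have bounded third moments. Their moments of order at most two converge. By \eqref{eq:strip}, so do their mixed third moments. Hence $\partial_1^2\partial_2D(0)=6\gamma_1^2\gamma_2$, computed in the coordinates of Section~\ref{sec:walk}, is continuous in $Q$. We conclude with Proposition~\ref{prop:dicho}.

\medskip
(iii) Consider Example~\ref{ex:B} at some $x<x_c$. By symmetry $y(x)=(v,v)$. Put
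$$f(p)=W_p(x)v^{p_1+p_2},\qquad\langle p\rangle=p_1+p_2+2,\qquad\mathsf m=\sum_pf(p)\langle p\rangle^2.$$
Since $\Omega$ is open, all moments of $f$ are finite and continuous in $x$. The condition $\nabla_yL=0$ reads $1/v-v=2\sum_p f(p)p_1$. Hence $v+1/v\le2+2\mathsf m$.

We sum the equation for $f$ against $h(p)=(p_1+1)(p_2+1)\langle p\rangle^2$, which vanishes when a coordinate equals $-1$. For the unit vectors $e_1,e_2$ we have
\begin{gather*}
h(p+e_1-e_2)+h(p-e_1+e_2)=2h(p)-2\langle p\rangle^2,\qquad h(p\pm e_i)=h(p)\pm\partial_{p_i}h(p)+O(\langle p\rangle^2),\\
h(p+q)=h(p)+q\cdot\nabla h(p)+h(q)+p\cdot\nabla h(q)+O(\langle p\rangle^2\langle q\rangle^2).
\end{gather*}
The terms in $h$ add up to $L\sum fh$, and $L<1$. The terms in $\nabla h$ cancel, because $\nabla_yL=0$. We are left with
$$2\mathsf m\le4+Cg(\mathsf m+\mathsf m^2),$$
where $C$ is an absolute constant. For small $g$ this excludes $\mathsf m=3$. As $x\to0$ we have $v\to1$ and $\mathsf m\to0$. By continuity $\mathsf m<3$ for all $x<x_c$, and by Fatou's lemma $\mathsf m\le3$ at $x_c$. So we are in case (B). Moreover, the steps other than $\pm(1,-1)$ account for a fraction $O(g)$ of $\E|\bk|^2$. Thus $\varrho\to-1$ and $\kappa\to\infty$ as $g\to0$. \qed

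\section{Comments}
We close with some questions that are not settled here.

In case (B) we obtained the exponent only for the tail sums. We expect $a_n\sim Cx_c^{-n}n^{-1-\kappa}$ when $\kappa>4$, as for the linear equations of \cite{DW}, and a logarithmic correction when $\kappa=4$.

The form $n^{-3}(\log n)^{-2}$ was found earlier by Bousquet-M\'elou \& Courtiel \cite{BC}, in an exactly solved model of planar maps carrying a spanning forest with a negative weight per component. We know of no direct link with parking. The equations for Potts-decorated maps contain negative signs and specializations of $F$, so they are not of the form \eqref{eq:main}.

With $d$ catalytic variables, a non-rigorous computation suggests that the analogue of case (A) is $n^{-2-d/2}(\log n)^{4/d-4}$. This agrees with \cite{CC} for $d=1$ and with Theorem~\ref{thm:main} for $d=2$. Proposition~\ref{prop:drift} does not use the dimension, but Proposition~\ref{prop:dicho} and the gluing lemma do.

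\begin{thebibliography}{99}\small
\bibitem{And} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.
\bibitem{BD} C. Banderier and M. Drmota, Combinatorics and asymptotics of positive systems of linear catalytic equations, arXiv:2605.22241.
\bibitem{BBR} O. Bernardi, M. Bousquet-M\'elou and K. Raschel, Counting quadrant walks via Tutte's invariant method, \emph{Comb. Theory} 1 (2021).
\bibitem{Ber} J. Bertoin, \emph{L\'evy processes}, Cambridge Univ. Press, 1996.
\bibitem{BRS} A. Bostan, K. Raschel and B. Salvy, Non-D-finite excursions in the quarter plane, \emph{J. Combin. Theory Ser. A} 121 (2014).
\bibitem{BC} M. Bousquet-M\'elou and J. Courtiel, Spanning forests in regular planar maps, \emph{J. Combin. Theory Ser. A} 135 (2015).
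\bibitem{BJ} M. Bousquet-M\'elou and A. Jehanne, Polynomial equations with one catalytic variable, algebraic series and map enumeration, \emph{J. Combin. Theory Ser. B} 96 (2006).
\bibitem{BM} M. Bousquet-M\'elou and M. Mishna, Walks with small steps in the quarter plane, \emph{Contemp. Math.} 520 (2010).
\bibitem{Br} W. G. Brown, On the existence of square roots in certain rings of power series, \emph{Math. Ann.} 158 (1965).
\bibitem{CB} J. W. Cohen and O. J. Boxma, \emph{Boundary value problems in queueing system analysis}, North-Holland, 1983.
\bibitem{CC} A. Contat and N. Curien, Universality for catalytic equations and fully parked trees, arXiv:2503.17348.
\bibitem{DW} D. Denisov and V. Wachtel, Random walks in cones, \emph{Ann. Probab.} 43 (2015).
\bibitem{DH} M. Drmota and E.-M. Hainzl, Universal asymptotic properties of positive functional equations with one catalytic variable, \emph{La Matematica} 2 (2023).
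\bibitem{DNY} M. Drmota, M. Noy and G.-R. Yu, Universal singular exponents in catalytic variable equations, \emph{J. Combin. Theory Ser. A} 185 (2022).
\bibitem{FIM} G. Fayolle, R. Iasnogorodski and V. Malyshev, \emph{Random walks in the quarter-plane}, Springer, 1999.
\bibitem{FS} P. Flajolet and R. Sedgewick, \emph{Analytic combinatorics}, Cambridge Univ. Press, 2009.
\bibitem{Hoa} V. H. Hoang, Discrete harmonic functions for non-symmetric Laplace operators in the quarter plane, arXiv:2201.09985.
\bibitem{HRT} V. H. Hoang, K. Raschel and P. Tarrago, Constructing discrete harmonic functions in wedges, arXiv:2012.08947.
\bibitem{Kal} O. Kallenberg, \emph{Foundations of modern probability}, 2nd ed., Springer, 2002.
\bibitem{LP} M.-L. Lackner and A. Panholzer, Parking functions for mappings, \emph{J. Combin. Theory Ser. A} 142 (2016).
\bibitem{MPW} M. Menshikov, S. Popov and A. Wade, \emph{Non-homogeneous random walks}, Cambridge Univ. Press, 2017.
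\bibitem{Sch} G. Schaeffer, On universal singular exponents in equations with one catalytic parameter of order one, \emph{Proceedings of Eurocomb 2023}.
\end{thebibliography}

\end{document}
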